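# The sharp sparsity threshold for root-n inference in linear regression with unknown design covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference on one coefficient of an $s$-sparse linear model with $p>n$ covariates whose covariance is unknown and unstructured. For $p\le Cn$, Shinkyu and Sueishi proved that the debiased Lasso is asymptotically normal when $s=o(\sqrt{n/\log p})$. By changing only the pilot estimator, we weaken this condition to $s=o(\sqrt n)$, and to $s=o(\sqrt n/\log(ep/n))$ for general $p$. We prove that the latter condition is necessary for every procedure whenever $\liminf p/n>1$. We also prove a minimax lower bound of order $s/n$, up to logarithms, that holds for $s>\sqrt p$.

## 1. Introduction

We observe
$$Y=X\beta+\sigma\varepsilon,\qquad X\in\mathbb R^{n\times p},\quad p\ge n,\quad \|\beta\|_0\le s,$$
where $\varepsilon\sim N(0,I_n)$ is independent of $X$. The rows of $X$ are i.i.d. and centered. Their covariance $\Sigma$ is unknown and satisfies $\kappa^{-1}I\preceq\Sigma\preceq\kappa I$ for a fixed $\kappa>1$. No sparsity of $\Sigma^{-1}$ is assumed. The target is $\beta_1$. Throughout,
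$$L=\log(ep/n).$$

### Best previous results

*Sufficient conditions.* The debiased Lasso [21, 17, 8] is asymptotically normal when $s=o(\sqrt n/\log p)$. The version of Javanmard and Montanari [8] needs no sparsity of $\Sigma^{-1}$. Larger $s$ is allowed if $\Sigma$ is known or $\Sigma^{-1}e_1$ is sparse [9, 2]. Without extra information about $\Sigma$, the weakest condition we know of is
$$s=o\big(\sqrt{n/\log p}\big)\qquad\text{for Gaussian designs with }p\le Cn,$$
due to Shinkyu and Sueishi [14, Theorem 1 and Proposition 1].

*Lower bounds.* Cai and Guo [5] proved the lower bound $n^{-1/2}+s\log p/n$; see also [13, 9]. It requires $s\lesssim p^a$ for some $a<1/2$. The recent work of Xie and Huang [19] also uses this condition. When $p\asymp n$, these bounds give only the parametric rate. Lu [12] recently found the minimax rate for *dense* $\beta$ when $p/n$ stays in a compact subset of $(1,\infty)$. That rate is polynomially slower than $n^{-1/2}$, but it does not locate the sparsity at which root-$n$ inference fails.

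### What is new

1. An estimator computed from four Lasso fits is asymptotically normal when $sL=o(\sqrt n)$. For $p\le Cn$ this removes the logarithm from the condition of [14], with the same Gaussian term and the same variance.
2. This condition is necessary whenever $\liminf p/n>1$.
3. Above the threshold, the estimator's rate is minimax up to logarithms over a polynomial range of $s$, with no requirement that $s\le\sqrt p$.

## 2. The estimator and the main results

Let $\hat\Sigma=X^\top X/n$, and let $\psi(u)=\max(-1,\min(u,1))$. Fix constants $A_0\ge8\sqrt\kappa$ and $A_1>0$, and an integer $m\ge s$.

**Pilot.** Take three disjoint subsamples $(X^{(r)},Y^{(r)})$, $r=1,2,3$, each of size $N=\lfloor n/3\rfloor$. Compute
$$\hat\beta^{(r)}\in\arg\min_b\ \frac1{2N}\|Y^{(r)}-X^{(r)}b\|^2+\lambda_0\|b\|_1,\qquad \lambda_0=A_0\sigma\sqrt{\frac{\log(ep/m)}N},$$
and combine the three fits coordinatewise:
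$$\bar\beta_j=\hat\beta^{(1)}_j\,\psi\big(\hat\beta^{(2)}_j/\lambda_0\big)\,\psi\big(\hat\beta^{(3)}_j/\lambda_0\big).\tag{1}$$

**Debiasing.** This is the usual step, and it uses the full sample. With $\lambda_1=A_1\sqrt{L/n}$, let
$$\hat\gamma\in\arg\min_g\ \frac1{2n}\|X_1-X_{-1}g\|^2+\lambda_1\|g\|_1,\qquad \hat\tau^2=\frac1n\|X_1-X_{-1}\hat\gamma\|^2+\lambda_1\|\hat\gamma\|_1 .$$
Put $\hat\Theta=(1,-\hat\gamma^\top)^\top/\hat\tau^2$, $\hat\Omega=\hat\Theta^\top\hat\Sigma\hat\Theta$, and
$$\hat b=\bar\beta_1+\frac1n\hat\Theta^\top X^\top(Y-X\bar\beta).$$

**Theorem 1.** Suppose the rows of $X$ have sub-Gaussian norm at most $K_0$. There are $c_0,c,C>0$, depending only on $\kappa,K_0,A_0,A_1$, such that the following holds whenever $1\le s\le m\le c_0n/L$. We have
$$\sqrt n(\hat b-\beta_1)=W+\Delta,\qquad W\mid X\sim N(0,\sigma^2\hat\Omega).$$
For each $u>0$, with probability at least $1-u^{-2}-m/(19p)-Ce^{-cn}$, we have $C^{-1}\le\hat\Omega\le C$ and
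$$|\Delta|\le C\sigma\sqrt{\frac Ln}\Big(s\sqrt{\log(ep/m)}+u\sqrt m\Big).\tag{2}$$
In particular, if $sL=o(\sqrt n)$ and $m=s^2$, then for any $\hat\sigma$ with $\hat\sigma/\sigma\to1$ in probability,
$$\frac{\sqrt n(\hat b-\beta_1)}{\hat\sigma\,\hat\Omega^{1/2}}\Rightarrow N(0,1).\tag{3}$$

**Unknown $\sigma$.** The condition $sL=o(\sqrt n)$ implies $s\log p=o(n)$, so the scaled Lasso [15] gives a consistent $\hat\sigma$. In $\lambda_0$, replace $\sigma$ by $2^{\lceil\log_2(2\hat\sigma)\rceil}$. With probability tending to one, this is one of at most four nonrandom numbers in $[\sigma,8\sigma]$. A union bound over these values shows that (3) still holds.

**Choice of $m$.** Only an upper bound on the sparsity is used. By (2), if $p/n\to\infty$, then $m=\lfloor n/L^2\rfloor$ works for every $s=o(\sqrt n/L)$. If $p\le Cn$, then any $m$ with $\sqrt n\le m=o(n)$ works for every $s=o(\sqrt{n/\log(ep/m)})$. This logarithm may diverge arbitrarily slowly.

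For the converse results, let $\mathcal P(s)$ be the set of models above with Gaussian rows and $\sigma=1$. Call a pair of statistics $(\tilde b,\tilde v)$, with $\tilde v>0$, a *root-$n$ normal procedure* if, along every sequence of models in $\mathcal P(s)$,
$$(\tilde b-\beta_1)/\tilde v\Rightarrow N(0,1)\qquad\text{and}\qquad\sqrt n\,\tilde v=O_P(1).$$
Define the minimax error
$$R(n,p,s)=\inf\Big\{r>0:\ \text{some estimator }\tilde b\text{ has }\sup_{P\in\mathcal P(s)}P(|\tilde b-\beta_1|>r)\le\tfrac14\Big\}.$$

**Theorem 2 (sharp threshold).** Suppose $\liminf p/n>1$ and $s\ge2$.

(a) A root-$n$ normal procedure exists if and only if $s\log(ep/n)=o(\sqrt n)$.

(b) $R(n,p,s)=O(n^{-1/2})$ if and only if $s\log(ep/n)=O(\sqrt n)$.

**Theorem 3 (rates above the threshold).**

(a) If $n$ is large and $s\le c_0n/L$, then $R(n,p,s)\le C(n^{-1/2}+sL/n)$.

(b) For each $\gamma>1$ there are $\theta=\theta(\gamma,\kappa)\in(\frac12,1)$ and $c=c(\gamma,\kappa)>0$ such that, for large $n$, all $p>\lceil\gamma n\rceil$ and all $\sqrt n\le s\le n^\theta$,
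$$R(n,p,s)\ge\frac{c\,s}{n\,\log^8(es/\sqrt n)}.$$
Moreover, $\theta(\gamma,\kappa)\to1$ as $\gamma\to\infty$.

For example, suppose $p/n\to\infty$, $\log p=O(\log n)$, and $s=n^a$ with $\frac12\le a<1$. Then the minimax error is $s/n$ up to logarithmic factors, whether or not $s\le\sqrt p$.

When $p/n$ is bounded, some restriction $\theta<1$ is unavoidable. Applying Lu's estimator [12] to Lasso residuals on a held-out half of the sample gives error $O_P(n^{-a'})$, for a fixed $a'>0$, whenever $s\log p=o(n)$. We do not determine the best $\theta$ or the exact logarithmic factors in Theorem 3. Our lower bounds do not cover $p/n\to1$.

Below, $c$ and $C$ are positive constants that may change from line to line.

## 3. Proof of Theorem 1

The standard argument bounds $\Delta$ using the $\ell_1$ *error* of the pilot. For every pilot, that error is at least of order $\sigma s\sqrt{\log(p/s)/n}$ in the worst case [1]. We instead bound the $\ell_1$ norm of the pilot's *bias* and control its fluctuations separately. The product in (1) makes the bias at null coordinates a second-order quantity.

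The level $\sqrt{\log(ep/s^2)}$ is suggested by the sequence-model results of Collier, Comminges and Tsybakov [7]. Step 1 of Lemma 2 adapts known arguments on the sparsity of the Lasso and on small penalties [20, 16].

### 3.1 The design

Put $\Gamma=4\kappa$. Say that a matrix $A$ satisfies $\mathrm D(M)$ if
$$\Gamma^{-1}\|v\|^2\le\|Av\|^2\le\Gamma\|v\|^2\qquad\text{whenever }\|v\|_1\le\sqrt M\|v\|.$$
This covers every $v$ with $\|v\|_0\le M$.

**Lemma 1.** There is $c_1\in(0,1)$ such that, if $M:=c_1n/L\ge1$, then $X/\sqrt n$ and the three matrices $X^{(r)}/\sqrt N$ all satisfy $\mathrm D(M)$ with probability at least $1-Ce^{-cn}$.

*Proof.* We use the matrix deviation inequality [18, §9.1]. Let $G$ have $N$ independent isotropic sub-Gaussian rows, and let $T$ be a bounded set with Gaussian width $w(T)$. Then, with probability at least $1-2e^{-u^2}$,
$$\sup_{v\in T}\big|\|Gv\|-\sqrt N\|v\|\big|\le C\Big(w(T)+u\sup_{v\in T}\|v\|\Big).$$
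Apply this to each whitened design with $T=\Sigma^{1/2}\{v:\|v\|\le1,\ \|v\|_1\le\sqrt M\}$. By [18, §10.3],
$$w(T)^2\le CM\log(ep/M)\le Cc_1\big(2+\log(1/c_1)\big)n.$$
Now take $c_1$ and $u/\sqrt n$ to be small constants. ∎

### 3.2 The pilot

**Lemma 2.** Let $A^{(1)},A^{(2)},A^{(3)}$ be fixed $N\times p$ matrices satisfying $\mathrm D(M)$. Suppose
$$\|\beta\|_0\le s\le m\le p,\qquad M\ge130\Gamma^2m,\qquad \lambda\ge4\sqrt{\Gamma\log(ep/m)}.$$
Let $y_r=A^{(r)}\beta+g_r$, where the $g_r$ are independent $N(0,I_N)$. Let $b_r$ minimize $\frac12\|y_r-A^{(r)}b\|^2+\lambda\|b\|_1$, and set $\bar\beta_j=b_{1j}\psi(b_{2j}/\lambda)\psi(b_{3j}/\lambda)$.

Then there is an event $\mathcal G$ with $P(\mathcal G^c)\le m/(19p)$ such that, for every fixed $w\in\mathbb R^p$,
$$\big\|E[\bar\beta\mid\mathcal G]-\beta\big\|_1\le C\lambda s,\qquad \operatorname{Var}(w^\top\bar\beta\mid\mathcal G)\le Cm\|w\|_\infty^2 .$$
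Here $C$ depends only on $\Gamma$.

*Proof.* Let $S=\operatorname{supp}\beta$. First consider one subsample, with design $A=A^{(r)}$ and noise $g$. The set
$$\mathcal G_r=\big\{g:\operatorname{dist}\big(A^\top g,[-\lambda/2,\lambda/2]^p\big)\le\lambda\sqrt m\big\}$$
is convex and symmetric. Each $A_j^\top g$ has variance at most $\Gamma$, so
$$E\big(|A_j^\top g|-\lambda/2\big)_+^2\le2\Gamma e^{-\lambda^2/(8\Gamma)}\le2\Gamma\Big(\frac m{ep}\Big)^2.$$
Markov's inequality gives $P(g\notin\mathcal G_r)\le m/(8e^2p)$. Hence $\mathcal G=\{g_r\in\mathcal G_r\text{ for }r=1,2,3\}$ has the stated probability.

From now on, all expectations are conditional on $\mathcal G$. The $g_r$ remain independent and symmetric. We use the Brascamp–Lieb inequality [4] in this form: under a standard Gaussian law conditioned on a convex set, an $\ell$-Lipschitz function has variance at most $\ell^2$.

Let $h(g)=b-\beta$ be the Lasso error. We compare it with
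$$h^\circ(g)\in\arg\min_h\ \tfrac12\|g-Ah\|^2+\lambda\|h_{S^c}\|_1.$$
Both vectors satisfy optimality conditions of the form
$$A^\top g-A^\top Ah=\lambda\zeta,\qquad\|\zeta\|_\infty\le1,\qquad\zeta_jh_j=|h_j|\quad(j\notin S).\tag{4}$$
For $h^\circ$ we also have $\zeta_S=0$.

*Step 1: size and sparsity.* Let $g\in\mathcal G_r$, and let $h$ satisfy (4). Write $A^\top g=u+v$ with $\|u\|_\infty\le\lambda/2$ and $\|v\|\le\lambda\sqrt m$. Since $\zeta^\top h\ge\|h\|_1-2\|h_S\|_1$, multiplying (4) by $h^\top$ gives
$$\|Ah\|^2+\tfrac\lambda2\|h\|_1\le3\lambda\sqrt m\|h\|.$$
Thus $\|h\|_1\le6\sqrt m\|h\|$, and $\mathrm D(M)$ yields
$$\|h\|\le3\Gamma\lambda\sqrt m,\qquad\|Ah\|\le3\sqrt\Gamma\lambda\sqrt m.\tag{5}$$
Let $T\subseteq\operatorname{supp}(h)\setminus S$ with $|T|\le M$. Since $|\zeta_j|=1$ on $T$,
$$\tfrac\lambda2\sqrt{|T|}\le\|v\|+\|A_T^\top Ah\|\le4\Gamma\lambda\sqrt m.$$
So every such $T$ has $|T|\le64\Gamma^2m<\lfloor M\rfloor$. The same bound must therefore hold for the whole set $\operatorname{supp}(h)\setminus S$. Consequently
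$$|S\cup\operatorname{supp}h|\le65\Gamma^2m\le M/2.\tag{6}$$

*Step 2: stability.* By (6), $\mathrm D(M)$ applies to the difference of any two vectors from Step 1. Let $h,h'$ solve the same minimization problem at $g,g'\in\mathcal G_r$. Monotonicity of the subdifferential gives $\|A(h-h')\|^2\le(g-g')^\top A(h-h')$. Hence
$$\|h-h'\|\le\sqrt\Gamma\|g-g'\|.\tag{7}$$
In particular, both minimizers are unique on $\mathcal G_r$, and $h^\circ$ is an odd function of $g$.

Now subtract the conditions (4) for $h$ and $h^\circ$ at the same $g$, and multiply by $(h-h^\circ)^\top$. Coordinates outside $S$ contribute nonpositive terms, so
$$\|A(h-h^\circ)\|^2\le\lambda\|(h-h^\circ)_S\|_1\le\lambda\sqrt s\|h-h^\circ\|.$$
Therefore
$$\|h-h^\circ\|\le\Gamma\lambda\sqrt s.\tag{8}$$

*Step 3: bias.* Put $d_{rj}=E|h_{rj}-h^\circ_{rj}|$. By (8), $\sum_jd_{rj}^2\le\Gamma^2\lambda^2s$.

For $j\notin S$, oddness of $h^\circ$ and $\psi$ gives $|Eb_{1j}|\le d_{1j}$ and $|E\psi(b_{2j}/\lambda)|\le d_{2j}/\lambda$. By independence and Cauchy–Schwarz,
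$$\sum_{j\notin S}|E\bar\beta_j|\le\lambda^{-1}\sum_jd_{1j}d_{2j}\le\Gamma^2\lambda s.$$

For $j\in S$,
$$|\beta_j|\,\big|\operatorname{sign}\beta_j-\psi(b_{rj}/\lambda)\big|\le2(\lambda+|h_{rj}|),$$
because the left side vanishes when $|\beta_j|\ge\lambda+|h_{rj}|$. It follows that
$$|\bar\beta_j-\beta_j|\le|h_{1j}|+2|h_{2j}|+2|h_{3j}|+4\lambda.$$
The variable $h^\circ_{rj}$ is centered, and by (7) its variance is at most $\Gamma$. Thus $E|h_{rj}|\le d_{rj}+\sqrt\Gamma$. Sum over $S$, using $\sum_{j\in S}d_{rj}\le\Gamma\lambda s$ and $\lambda\ge1$. This proves the bias bound.

*Step 4: variance.* It suffices to show that $w^\top\bar\beta$ is $C\sqrt m\|w\|_\infty$-Lipschitz in each $g_r$.

If $g_1$ changes to $g_1'$, then (6) and (7) bound the change in $w^\top\bar\beta$ by
$$\|w\|_\infty\|h_1-h_1'\|_1\le C\sqrt m\|w\|_\infty\|g_1-g_1'\|.$$

Suppose $g_2$ changes to $g_2'$. Let $I$ be the set of $j$ with $b_{1j}\ne0$ and $\psi(b_{2j}/\lambda)\ne\psi(b'_{2j}/\lambda)$. For $j\in I$, the segment from $b_{2j}$ to $b_{2j}'$ meets $[-\lambda,\lambda]$. Hence
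$$|b_{1j}|\le\lambda+|h_{1j}|+|h_{2j}|+|h'_{2j}|.$$
By (5) and (6), $\|(b_1)_I\|\le C\lambda\sqrt m$. The change in $w^\top\bar\beta$ is therefore at most
$$\|w\|_\infty\|(b_1)_I\|\,\|h_2-h_2'\|/\lambda\le C\sqrt m\|w\|_\infty\|g_2-g_2'\|.$$
The argument for $g_3$ is identical. ∎

### 3.3 Completing the proof

Take $c_0=c_1/(130\Gamma^2)$, and condition on a design in the event of Lemma 1.

Let $v=(1,-\hat\gamma^\top)^\top$. If $\|v\|_1\le\sqrt M\|v\|$, then $\hat\tau^2\ge1/\Gamma$. Otherwise $\|\hat\gamma\|_1\ge\sqrt M-1\ge\sqrt M/2$, so $\hat\tau^2\ge A_1\sqrt{c_1}/2$. In both cases $\hat\tau^2\ge c$.

Put $w=\hat\Sigma\hat\Theta-e_1$. The optimality conditions for $\hat\gamma$ give $w_1=0$ and
$$\|w\|_\infty\le\lambda_1/\hat\tau^2\le C\sqrt{L/n}.$$
Also $\hat\Omega\le1/\hat\tau^2\le C$. Cauchy–Schwarz applied to $e_1^\top\hat\Sigma\hat\Theta=1$ gives $\hat\Omega\ge1/\hat\Sigma_{11}\ge1/\Gamma$.

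The decomposition in the theorem holds with
$$W=\sigma\hat\Theta^\top X^\top\varepsilon/\sqrt n,\qquad\Delta=-\sqrt n\,w^\top(\bar\beta-\beta).$$
The vector $w$ depends only on $X$. Apply Lemma 2 with designs $X^{(r)}/\sqrt N$, coefficient vector $\sqrt N\beta/\sigma$, and $\lambda=\sqrt N\lambda_0/\sigma$. Chebyshev's inequality gives (2).

Finally, suppose $\delta=sL/\sqrt n\to0$ and $m=s^2$. Then $m\le c_0n/L$ eventually, $m/p\to0$, and $\log(ep/m)=L+2\log(L/\delta)$. The right side of (2) is at most
$$C\sigma\delta\big(\sqrt{3+2\log(1/\delta)}+u\big).$$
Thus $\Delta/\sigma=o_P(1)$, and (3) follows. ∎

## 4. Two hard priors

For a prior $\Pi$ on $(\Sigma,\beta)$, let $P_\Pi^+$ be the mixture law of $(X,Y)$. Let $P_\Pi^-$ be the mixture law when $\beta$ is replaced by $-\beta$. Equivalently, $P_\Pi^-$ is the law of $(X,-Y)$ under $P^+_\Pi$. Write
$$\mathsf d(\Pi)=\mathrm{TV}(P^+_\Pi,P^-_\Pi).$$
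Call $\Pi$ a *$t$-prior* if it is supported on $\mathcal P(s)\cap\{\beta_1=t\}$, where $t>0$.

**Lemma 3.**

(a) If a $t$-prior has $\mathsf d(\Pi)<1/2$, then $R(n,p,s)\ge t$.

(b) If a root-$n$ normal procedure exists, there is $c_*>0$ with the following property. Every sequence of $t$-priors with $\sqrt n\,t\to t_0\in(0,1]$ satisfies $\liminf\mathsf d(\Pi)\ge c_*t_0$.

*Proof.* (a) An estimator achieving a radius $r<t$ would have $P^+_\Pi(\tilde b>0)\ge3/4$ and $P^-_\Pi(\tilde b>0)\le1/4$.

(b) The defining properties hold along every sequence of models, so they hold uniformly over $\mathcal P(s)$. Choose $V\ge1$ with $\limsup_n\sup_PP(\sqrt n\tilde v>V)\le0.1$.

Let $\chi(u)=2\psi(u/2)$ and $T=(\tilde b-t)/\tilde v$. Under $P_\Pi^+$ we have $T\Rightarrow N(0,1)$, so $E\chi(T)\to0$. The difference $\chi(T+t/\tilde v)-\chi(T)$ is nonnegative. It is at least $\min(1,\sqrt n\,t/V)$ on the event $\{|T|\le1,\ \sqrt n\tilde v\le V\}$, which eventually has probability at least $1/2$. Therefore
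$$\liminf E^+_\Pi\chi(\tilde b/\tilde v)\ge t_0/(2V).$$
In the same way, $\limsup E^-_\Pi\chi(\tilde b/\tilde v)\le-t_0/(2V)$. Since $|\chi|\le2$, the claim holds with $c_*=1/(4V)$. ∎

### 4.1 A prior for $p/n\to\infty$

In this case a variant of the construction in [13, 5] locates the threshold.

**Proposition 4.** Fix $t_0>0$. Suppose $p/n\to\infty$, $s\ge2$, and $sL\ge16t_0\sqrt n$. For $t=t_0/\sqrt n$, there are $t$-priors with $\mathsf d(\Pi)\to0$.

*Proof.* Let $k=\lceil8t_0\sqrt n/L\rceil\le s-1$. Let $\xi\in\mathbb R^{p-1}$ equal $k^{-1/2}$ on a uniformly random set of $k$ coordinates, and zero elsewhere. Take
$$\Sigma=\begin{pmatrix}1&-\sqrt t\,\xi^\top\\-\sqrt t\,\xi&I\end{pmatrix},\qquad\beta=\begin{pmatrix}t\\\sqrt t\,\xi\end{pmatrix}.$$
These models belong to $\mathcal P(s)$ for large $n$.

In one observation $(x,z,y)$, the variables $x$ and $y$ are independent, $\operatorname{Var}y=1+t(1-t)$, and $\operatorname{Cov}(z,y)=\sqrt t(1-t)\xi$. So the only dependence is between $\xi^\top z$ and one fixed linear combination of $(x,y)$. Their correlation $\vartheta$ satisfies $\vartheta^2\le2t$.

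Let $P^0$ be the law of the sample when $x,z,y$ are independent with the same marginals. Let $\xi'$ be an independent copy of $\xi$. Mehler's formula gives
$$1+\chi^2(P^+_\Pi\,\|\,P^0)=E(1-\vartheta^2\xi^\top\xi')^{-n}\le Ee^{4nt\,\xi^\top\xi'}.$$
The overlap $k\,\xi^\top\xi'$ is hypergeometric. Its moment generating function is bounded by that of $\mathrm{Bin}(k,k/(p-1))$. Since $4nt/k\le L/2$ and $k^2=O(n)$, the right side is at most
$$\exp\Big(\frac{k^2e^{L/2}}{p-1}\Big)=\exp\big(O(\sqrt{n/p})\big)\to1.$$
Finally, $P^0$ is invariant under $Y\mapsto-Y$, so $\mathsf d(\Pi)\le2\,\mathrm{TV}(P_\Pi^+,P^0)\to0$. ∎

### 4.2 A prior that works beyond $\sqrt p$

Fix $\gamma>1$, and define
$$\rho=\Big(\frac{2\sqrt\gamma}{1+\gamma}\Big)^{1/2}<1,\qquad H=\frac3{\sqrt{1-\rho}},\qquad q=\max\Big(1,\frac9{\kappa-1}\Big),$$
$$B=4e(1+2q),\qquad\omega=\frac{\log(1/\rho)}{3\log B},\qquad\theta=\frac{1+\omega}{2+\omega}.$$
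Then $\frac12<\theta<1$, and $\theta\to1$ as $\gamma\to\infty$.

**Proposition 5.** Suppose $p>d:=\lceil\gamma n\rceil$, $s\to\infty$, and $s\le n^\theta$. Let $\eta\in(0,1]$ and let $K\ge1$ be an integer; both may depend on $n$. For large $n$ there is a $t$-prior with
$$t=\frac{\eta s}{64HdK^8},\qquad\mathsf d(\Pi)\le C\Big(\eta^2+\frac{\eta s}{\sqrt n}2^{-K}\Big)+o(1).$$
The constant $C$ does not depend on $\eta$ or $K$.

Covariates after the first $d+1$ will be independent standard normal variables with zero coefficients. We may therefore assume $p=d+1$. Write $X=(x,Z)$ with $x\in\mathbb R^n$.

The plan is as follows. Since $d>n$, there is a vector $\mu(X)$ with $x+Z\mu(X)\approx0$, so the direction $(1,\mu(X))$ is almost invisible in the data. A prior is not allowed to depend on $X$. We instead couple $\Sigma$ and $\beta$ so that the *conditional* law of $\beta$ given $X$ imitates a symmetric law shifted in this direction.

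We use moment matching in the spirit of [11, 6], and the Poisson estimator of an exponential from the simulation literature [3]. Spectral approximation for unknown covariances also appears in [10, 12].

**Lemma 6.** Let $0<\alpha\le1/2$ and $\tau=\alpha/(32K^8)$. Let $\nu$ be the uniform law on $[-1,1]^2$, and let $P_0=(1-\alpha)\delta_{(0,0)}+\alpha\nu$. There is a probability law $P_1$ on $[-1,1]^2$, with mass $1-\alpha$ at the origin, such that
$$D(h,y):=\int e^{h\xi+yb}\,dP_1(\xi,b)-e^{\tau hy}\int e^{h\xi+yb}\,dP_0(\xi,b)$$
satisfies, for all complex $h$ and $y$,
$$|D(h,y)|\le\alpha2^{-K}\exp\big(4|h|+4|y|+|hy|/16\big).\tag{9}$$

*Proof.* Consider polynomials $f(\xi,b)$ of degree at most $K$ in each variable, with norms taken on $[-1,1]^2$. Markov's polynomial inequality gives $\|\partial_\xi\partial_bf\|_\infty\le K^4\|f\|_\infty$. Expansion in Legendre polynomials gives $\|f\|_\infty\le(K+1)^2\|f\|_{L^2(\nu)}$. Hence the functional
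$$\ell(f)=\int\big(e^{\tau\partial_\xi\partial_b}-1\big)f\,dP_0$$
satisfies $|\ell(f)|\le2\tau K^4(K+1)^2\|f\|_{L^2(\nu)}$.

Its Riesz representer $r$ in this polynomial space satisfies
$$\|r\|_\infty\le2\tau K^4(K+1)^4\le\alpha,\qquad\int r\,d\nu=\ell(1)=0.$$
So $P_1=P_0+r\nu$ is a probability law, and $\int f\,dP_1=\int e^{\tau\partial_\xi\partial_b}f\,dP_0$ for all such $f$.

Taking $f=(h\xi+yb)^j$ for $j\le K$ shows that $z\mapsto D(zh,zy)$ has a zero of order greater than $K$ at $0$. Also
$$|D(h,y)|\le e^{|h|+|y|}\big(\alpha+\tau|hy|e^{\tau|hy|}\big)\le\alpha\exp\big(2|h|+2|y|+|hy|/64\big).$$
The maximum principle for $D(zh,zy)/z^K$ on $|z|\le2$ now gives (9). ∎

**Proof of Proposition 5.** Apply Lemma 6 with $\alpha=\eta s/d$, so that $t=\tau/(2H)$. Set
$$k=\Big\lfloor\frac{(1-\theta)\log n}{3\log B}\Big\rfloor,\qquad J=\Big\lfloor\frac n{\log^2n}\Big\rfloor.$$
Since $(1-\theta)\omega=2\theta-1$, we have
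$$B^k\le n^{(1-\theta)/3},\qquad\frac s{\sqrt n}\rho^k\le\rho^{-1}n^{1/2-\theta}\to0,\qquad(k+1)J=o(n).\tag{10}$$

We use the standard bound for an $a\times b$ standard Gaussian matrix with $a\ge b$. Each of the events $s_{\max}>\sqrt a+\sqrt b+u$ and $s_{\min}<\sqrt a-\sqrt b-u$ has probability at most $e^{-u^2/2}$.

*Step 1: an almost invisible direction.* For $0\le l\le k$, let $q_l=qd(1+l/k)$. Define $a_l$ by the partial fraction expansion
$$f(u):=\frac{(1-u/(d+n))^k}{\prod_{l=0}^k(1+u/q_l)}=\sum_{l=0}^k\frac{a_l}{1+u/q_l}.$$
Then $\sum_la_l=f(0)=1$, and
$$a_l=\frac{(1+q_l/(d+n))^k}{\prod_{j\ne l}(1-q_l/q_j)}.$$
Since $|1-q_l/q_j|\ge|j-l|/(2k)$,
$$\sum_l|a_l|\le(1+2q)^k(2k)^k\sum_l\frac1{l!(k-l)!}\le B^k.$$

Define
$$\mu_l=-(q_lI+Z^\top Z)^{-1}Z^\top x,\qquad\mu=\sum_la_l\mu_l,\qquad h=h(X)=\frac{\sqrt d}H\mu.$$
Then $x+Z\mu_l=(I+ZZ^\top/q_l)^{-1}x$, and hence $x+Z\mu=f(ZZ^\top)x$. Let
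$$\mathcal E=\Big\{\|x\|\le2\sqrt n,\ \ \Big\|I-\frac{ZZ^\top}{d+n}\Big\|_{\rm op}\le\rho\Big\}.$$
On $\mathcal E$,
$$\|x+Z\mu\|\le2\sqrt n\rho^k,\qquad\|Z\|_{\rm op}\le2\sqrt d,\qquad\|\mu_l\|\le1,\qquad\|h\|\le\sqrt d.\tag{11}$$
The third bound follows from $\|\mu_l\|\le\|x\|/(2\sqrt{q_l})$. For the fourth, note that $\mu$ lies in the row space of $Z$, that $\|Z\mu\|\le4\sqrt n$, and that $ZZ^\top\succeq2n(1-\rho)I$. Thus $\|\mu\|\le H$.

*Step 2: a reference law.* Introduce vectors $V=(v_{li})$ in $\mathbb R^d$, indexed by $0\le l\le k$ and $1\le i\le J$. Let $Q$ be the law of $(V,X)$ with density proportional to
$$\exp\Big\{-\frac12\|X\|_F^2-\frac12\sum_{l,i}\Big(\|v_{li}\|^2+\frac{\|x+Zv_{li}\|^2}{q_l}\Big)\Big\}.$$
Write $g_{li}=(1,v_{li}^\top)^\top$. Both conditional laws are explicit.

- Given $V$, the rows of $X$ are i.i.d. $N(0,\Sigma(V))$, where $\Sigma(V)^{-1}=I+\sum_{l,i}g_{li}g_{li}^\top/q_l$.
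- Given $X$, the $v_{li}$ are independent, with $v_{li}\sim N\big(\mu_l,(I+Z^\top Z/q_l)^{-1}\big)$.

Always $\Sigma(V)\preceq I$. The covariance of a row of $Z$ lies between $I$ and the projection onto $\operatorname{span}(v_{li})^\perp$, which has rank $d-o(n)$. So, given $V$, the matrix $ZZ^\top$ lies between two standard Wishart matrices with $(\gamma+o(1))n$ degrees of freedom. After division by $d+n$, their extreme eigenvalues converge to $1\pm\rho^2$. Since $\rho^2<\rho$,
$$\sup_VQ(\mathcal E^c\mid V)\to0.\tag{12}$$

Let $G$ be the matrix with columns $g_{li}$. Given $X\in\mathcal E$, its mean has Frobenius norm at most $\sqrt{2(k+1)J}=o(\sqrt d)$. Its centered columns are independent Gaussians with covariance at most $I$. Anderson's inequality and the singular value bound give $Q(\|G\|_{\rm op}>3\sqrt d\mid X)\le e^{-d/2}$ for large $n$. If $\|G\|_{\rm op}\le3\sqrt d$, then $\Sigma(V)^{-1}\preceq(1+9/q)I\preceq\kappa I$. Therefore
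$$Q\big(\Sigma(V)\not\succeq\kappa^{-1}I\mid X\big)\le e^{-d/2}\qquad(X\in\mathcal E).\tag{13}$$

*Step 3: a weight that does not involve $X$.* For $\xi\in[-1,1]^d$ with $\|\xi\|_0<s$, put
$$y_{li}=\frac{2\sqrt d\,a_l}{HJ}\,\xi^\top v_{li},\qquad T(\xi,V)=\prod_{l=0}^k\ \sum_{j=0}^Je^{-J/2}\frac{(J/2)^j}{j!}\prod_{i=1}^j|1+y_{li}|.$$
We claim that, uniformly in such $\xi$ and in $X\in\mathcal E$,
$$E_Q[T\mid X]=(1+o(1))e^{\xi^\top h},\qquad E_Q[T^2\mid X]\le e^{2\xi^\top h+o(n)}.\tag{14}$$

Given $X$, the $y_{li}$ are independent Gaussians, and $\frac J2\sum_lE[y_{l1}\mid X]=\xi^\top h$. By (10) and (11), their absolute means and standard deviations are at most
$$\delta_n:=2\sqrt{ds}\,B^k/J\le Cn^{-(1-\theta)/6}\log^2n.$$
Thus
$$m_l:=E\big[|1+y_{l1}|\,\big|\,X\big]=1+E[y_{l1}\mid X]+O(e^{-c/\delta_n^2}).$$
By independence,
$$E_Q[T\mid X]=\prod_le^{J(m_l-1)/2}\,P\big(\mathrm{Poisson}(Jm_l/2)\le J\big).$$
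Each Poisson probability is $1-O(e^{-cJ})$. This proves the first part of (14).

For the second part, apply Jensen's inequality to each sum over $j$. This gives
$$E_Q[T^2\mid X]\le\prod_l\exp\Big\{\frac J2\big(E[(1+y_{l1})^2\mid X]-1\big)\Big\}\le e^{2\xi^\top h+(k+1)J\delta_n^2}.$$

*Step 4: the prior.* Let $\mathcal S$ be the event that fewer than $s$ of the pairs $(\xi_j,b_j)$, $1\le j\le d$, are nonzero. Define a law on $(\xi,b,V,X)$ by
$$d\mathbb P\ \propto\ \mathbf 1_{\mathcal S}\,T(\xi,V)\,dP_1^{\otimes d}(\xi,b)\,dQ(V,X).$$
This measure can be normalized, because $T$ is positive and has polynomial growth in $V$. Set
$$\Sigma=\Sigma(V),\qquad\beta=\Big(t,\ \frac{b^\top}{2\sqrt d}\Big)^\top,\qquad Y=X\beta+\varepsilon.$$

The weight does not involve $X$. So, given $(\xi,b,V)$, the rows of $X$ are still exactly i.i.d. $N(0,\Sigma)$. We have therefore defined a mixture of Gaussian regression models with $\|\beta\|_0\le s$ and $\beta_1=t$. By (12), $\mathbb P(\mathcal E)\to1$.

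Given $(\xi,b,X)$, the law of $V$ has density $T/E_Q[T\mid X]$ with respect to $Q(\cdot\mid X)$. Cauchy–Schwarz, (13) and (14) give
$$\mathbb P(\Sigma\not\succeq\kappa^{-1}I)\le\mathbb P(\mathcal E^c)+e^{-d/4+o(n)}\to0.$$
Let $\Pi$ be the law of $(\Sigma,\beta)$ conditioned on $\Sigma\succeq\kappa^{-1}I$. It is a $t$-prior. Moreover, $P_\Pi^+$ is within $o(1)$ in total variation of the law of $(X,Y)$ under $\mathbb P$.

*Step 5: reduction to conditionally independent coordinates.* By (14), the law of $(\xi,b,X)$ under $\mathbb P$ is within $o(1)$ in total variation of the law
$$d\mathbb P'\ \propto\ \mathbf 1_{\mathcal S}\mathbf 1_{\mathcal E}\,e^{\xi^\top h(X)}\,dP_1^{\otimes d}(\xi,b)\,dQ(X).$$

We first bound the coordinates of $h$ under $\mathbb P'$. The $X$-marginal of $Q$ and the event $\mathcal E$ are invariant under $Z\mapsto ZO^\top$ for orthogonal $O$. This map sends $h$ to $Oh$. So $h$ is spherically symmetric under $Q(\cdot\mid\mathcal E)$, and
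$$E_Q[e^{v^\top h}\mid\mathcal E]=\Psi(\|v\|^2),\qquad\Psi(z)=\sum_{i\ge0}\frac{E_Q[\|h\|^{2i}\mid\mathcal E]}{4^i\,i!\,(d/2)_i}z^i,$$
where $(\cdot)_i$ is the rising factorial. Since $\|h\|^2\le d$, comparing coefficients gives $0\le\Psi'\le\Psi/2$ on $[0,\infty)$. Hence, for real $u$,
$$E'[e^{uh_j}\mid\xi,b]=\frac{\Psi(\|\xi+ue_j\|^2)}{\Psi(\|\xi\|^2)}\le e^{|u|+u^2/2}.$$
This implies $\mathbb P'(|h_j|>1+r)\le2e^{-r^2/2}$ for $r>0$. In particular,
$$\max_jE'\exp\big(8|h_j|+h_j^2/16\big)\le C.\tag{15}$$

For $i=0,1$ and $u\in\mathbb R$, let $P_i^{u}$ be the probability law proportional to $e^{u\xi}P_i(d\xi,db)$. Under $\mathbb P'$, given $X$, the pairs $(\xi_j,b_j)$ have law $\bigotimes_jP_1^{h_j}$ conditioned on $\mathcal S$.

Let $\mathbb P''$ have the same $X$-marginal as $\mathbb P'$, and conditional law $\bigotimes_jP_1^{h_j}$ without that conditioning. Under $\mathbb P''$, given $X$, pair $j$ is nonzero with probability at most $2\alpha e^{|h_j|}$. By (15), the number of nonzero pairs has second moment at most $C(\alpha d+\alpha^2d^2)$. Therefore
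$$\mathrm{TV}(\mathbb P',\mathbb P'')=\mathbb P''(\mathcal S^c)\le C(\eta/s+\eta^2)\le C\eta^2+o(1).\tag{16}$$

*Step 6: the response is almost symmetric.* Work under $\mathbb P''$ and condition on $X$. Let $g$ and $g'$ be independent standard Gaussian vectors, and put $U=b+g$. Since $\|Z\|_{\rm op}\le2\sqrt d$, the response can be generated as
$$Y=tx+\frac{ZU}{2\sqrt d}+\Big(I-\frac{ZZ^\top}{4d}\Big)^{1/2}g'.\tag{17}$$

We compare $U$ with $U^0=\tau h+b^0+g$. Here the $b^0_j$ are independent, and $b_j^0$ has the $b$-marginal of $P_0^{h_j}$. Each $b_j^0$ is symmetric, because $P_0$ is invariant under $b\mapsto-b$.

Let $\varphi$ be the standard normal density. Up to normalization, the densities of $U_j$ and $U_j^0$ are
$$f_1(u)=\int e^{h_j\xi}\varphi(u-b)\,dP_1,\qquad f_0(u)=\int e^{h_j\xi}\varphi(u-b-\tau h_j)\,dP_0.$$
Let $\zeta$ be a standard complex Gaussian, with $E|\zeta|^2=1$. For real $a$ and $a'$,
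$$\int\frac{\varphi(u-a)\varphi(u-a')}{\varphi(u)}\,du=e^{aa'}=Ee^{a\zeta+a'\bar\zeta}.$$
Expanding the square and using (9), we obtain
$$\int\frac{(f_1-f_0)^2}\varphi=E_\zeta|D(h_j,\zeta)|^2\le C\alpha^24^{-K}\exp\big(8|h_j|+h_j^2/16\big).$$

The atom of $P_1$ at the origin gives $f_1\ge\varphi/2$. The squared $L^2$ distance between the square roots of the normalized densities is therefore at most
$$\frac{4\int(\sqrt{f_1}-\sqrt{f_0})^2}{\int f_1}\le16\int\frac{(f_1-f_0)^2}\varphi.$$
Squared Hellinger distance is subadditive over products. Sum over $j$ and average over $X$ using (15). This shows that replacing $U$ by $U^0$ in (17) changes the law of $(X,Y)$ in total variation by at most
$$C\sqrt d\,\alpha2^{-K}\le C\frac{\eta s}{\sqrt n}2^{-K}.\tag{18}$$

Now $\tau h/(2\sqrt d)=t\mu$. After the replacement, the response therefore has the conditional law of
$$t(x+Z\mu)+\frac{Zb^0}{2\sqrt d}+\varepsilon.$$
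By (10) and (11), deleting the first term changes this law in total variation by at most $t\|x+Z\mu\|\le2t\sqrt n\rho^k=o(1)$. The remaining vector is symmetric given $X$.

Combining this with (16) and (18), $P^+_\Pi$ is within $C(\eta^2+\eta s2^{-K}/\sqrt n)+o(1)$ of a law invariant under $Y\mapsto-Y$. The triangle inequality completes the proof. ∎

## 5. Proofs of Theorems 2 and 3

**Theorem 3(a).** Apply Theorem 1 with $m=\lfloor c_0n/L\rfloor$ and $u=3$. Then $\log(ep/m)\le CL$, so (2) gives $|\Delta|\le C(1+sL/\sqrt n)$. The exceptional probability is at most $\frac19+\frac1{19}+o(1)$. Bounding the Gaussian term $W$ by a large constant keeps the total below $\frac14$. ∎

**Theorem 3(b).** Apply Proposition 5 with $K=\lceil\log_2(2s/\sqrt n)\rceil$ and a small constant $\eta$. For large $n$,
$$\mathsf d(\Pi)\le2C\eta+o(1)<\tfrac12.$$
Lemma 3(a) gives $R(n,p,s)\ge\eta s/(64HdK^8)$, which is the stated bound. ∎

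**Theorem 2(a).** Sufficiency is Theorem 1.

For necessity, suppose that a root-$n$ normal procedure exists and that $sL\ge c\sqrt n$ along a subsequence. Pass to a further subsequence on which either $p/n\to\infty$ or $p/n$ is bounded.

If $p/n\to\infty$, Proposition 4 with $t_0=\min(1,c/16)$ contradicts Lemma 3(b).

If $p/n$ is bounded, then $s\ge c'\sqrt n$ for some $c'\in(0,1]$. Fix $\gamma\in(1,\liminf p/n)$. Apply Proposition 5 with sparsity $\lfloor c'\sqrt n\rfloor$, a fixed $K$, and $\eta=2^{-K}$. The resulting priors are supported on $\mathcal P(s)$ and satisfy
$$\sqrt n\,t\to t_0=\frac{c'2^{-K}}{64H\gamma K^8}\in(0,1],\qquad\limsup\mathsf d(\Pi)\le2C\,4^{-K}.$$
For large $K$ we have $2C\,4^{-K}<c_*t_0$. This contradicts Lemma 3(b). ∎

**Theorem 2(b).** Sufficiency is Theorem 3(a).

For necessity, suppose $sL/\sqrt n\to\infty$ along a subsequence, and split into the same two cases. If $p/n\to\infty$, Proposition 4 and Lemma 3(a) give $\liminf\sqrt n\,R(n,p,s)\ge t_0$ for every $t_0>0$. If $p/n$ is bounded, then $s/\sqrt n\to\infty$. Since $R$ is nondecreasing in $s$, Theorem 3(b) with sparsity $\min(s,\lfloor n^\theta\rfloor)$ gives $\sqrt n\,R(n,p,s)\to\infty$. ∎
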